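\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}
\title[Generic blow-up for the Keller-Segel system]{Generic blow-up is a single $8\pi$ collapse\\ in the planar parabolic-elliptic Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for an open and dense set of $L^1$ initial data of any given mass above $8\pi$, the solution of the parabolic-elliptic Keller-Segel system in the plane blows up at exactly one point, where it concentrates one steady state and exactly the mass $8\pi$. Collisions of several steady states and simultaneous blow-up at several points, which are both known to occur, can therefore be destroyed by arbitrarily small perturbations of the initial datum. No symmetry, and no closeness to a known solution, is assumed.
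\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the singularities of the parabolic-elliptic Keller-Segel system in the plane,
\begin{equation}\label{syst}
\begin{cases}\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla u)&\mbox{ in }(0,T)\times\R^2,\\
\nabla u=\nabla\Gamma*\rho,\quad \Gamma(x)=-\frac1{2\pi}\log|x|,&\\
\rho(0,\cdot)=\rho_0\geq0.&\end{cases}
\end{equation}
Here $\rho$ is a density of cells, which diffuse and move up the gradient of a chemical $u$ that they emit \cite{KS,JL}. The mass $M=\int\rho_0$ is conserved, and \eqref{syst} is the Wasserstein gradient flow of
$$J(\rho)=\int\rho\log\rho+\frac1{4\pi}\iint\log|x-y|\,\rho(x)\rho(y)\,\dd x\,\dd y.$$
The steady states, which we call \emph{bubbles}, all have mass $8\pi$. They are
$$U_{\lambda,a}(x)=\lambda^{-2}U\Big(\frac{x-a}\lambda\Big),\qquad U(x)=\frac8{(1+|x|^2)^2}.$$

Whatever the mass, a bounded datum gives a solution which stays bounded before the time $\|\rho_0\|_{L^\infty}^{-1}$. Carrillo and Santambrogio \cite{CS} proved this at the level of the JKO scheme, for arbitrary diffusions. Such estimates cannot last: the maximal existence time $T$ is finite exactly when $M>8\pi$ \cite{BDP,Wei}. The main question is then what happens at time $T$. By the work of Senba and Suzuki \cite{SS,Su1,Su2},
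$$\rho(t)\rightharpoonup\sum_p8\pi k_p\,\delta_{x_p}+f\qquad\mbox{as }t\to T,$$
with finitely many points $x_p$, integers $k_p\geq1$ and $f\in L^1$. We call $N(\rho_0):=\sum_pk_p$ the multiplicity of the blow-up.

Solutions with $N=1$ were built by Herrero and Vel\'azquez \cite{HV}, and stable ones in \cite{RS,CGMN1}. Radial solutions always behave in this way \cite{Miz,BC2}. Vel\'azquez \cite{Vel} asked for a classification without symmetry, and expected at first that every singularity is the collapse of one bubble. This is false. Following the formal analysis of \cite{SSV}, Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN2} constructed a collision of two bubbles, with $k_p=2$. Simultaneous blow-up at several points also occurs \cite{BDPM}. The authors of \cite{CGMN2} expect their collision to be unstable, and leave this open. Choi and Seo \cite{ChS} recently studied, in bounded domains, the different question of when generic solutions are unbounded. To our knowledge, nothing was known about the nature of generic singularities away from the constructed examples.

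We prove that the one-bubble picture is correct generically. Our main result, Theorem \ref{main}, states that
$$\{\rho_0:\ N(\rho_0)=1\}\ \mbox{ is open and dense in }\ X_M:=\Big\{\rho_0\in L^1(\R^2):\ \rho_0\geq0,\ \int\rho_0=M\Big\}$$
for every $M>8\pi$. For these data there is exactly one blow-up point, and $\rho(t)-U_{\lambda(t),a(t)}$ converges in $L^1$, with $\lambda(t)=o(\sqrt{T-t})$. We do not address the precise law of $\lambda$, nor bounded domains.

The statement is an analogue of the genericity problem for singularities of the mean curvature flow \cite{CM}. From that theory, see \cite{SX}, we take the idea of reaching an instability from the initial time through backward uniqueness. For \eqref{syst} there is no comparison principle, and the blow-up limits are sums of Dirac masses, around which one cannot simply linearize. Our argument is variational. Suppose that all data near $\rho_0$ have the same multiplicity $N\geq2$. Among them we minimize the width of one bubble at a time close to $T$, while preventing a second bubble from collapsing. The first bubble cannot collapse alone, so the minimizer satisfies an optimality condition, which involves the adjoint linearized equation. We show that near each bubble, however concentrated, the adjoint state equals $p+b\cdot x+c|x|^2$ up to fourth order, and that $c$ is asymptotically conserved. This contradicts the optimality condition.

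Section \ref{2} gives a local $L^\infty$ estimate and a Liouville theorem. Section \ref{3} uses them to describe an arbitrary singularity. The main theorem is proved in Section \ref{4}, and the estimate on the adjoint equation in Section \ref{5}.

\section{Local $L^\infty$-estimates and limits of solutions}\label{2}

We use the following facts from the Cauchy theory \cite{BM,Wei}. For $0\leq\rho_0\in L^1$, $\rho_0\neq0$, there is a unique maximal mild solution, on an interval $[0,T(\rho_0))$. It is smooth and positive for $t>0$, and its $L^\infty$ norm is locally bounded on $(0,T)$ and unbounded near $T$ if $T<\infty$. The time $T$ is lower semicontinuous in $L^1$. On compact subintervals of $[0,T)$ the solution depends continuously on $\rho_0$, in $L^1$, and in smooth norms away from $t=0$.

Symmetrizing the interaction term gives
\begin{equation}\label{weak}
\frac{\dd}{\dd t}\int\varphi\rho=\int\Delta\varphi\,\rho-\frac1{4\pi}\iint k_\varphi\,\rho\otimes\rho,\qquad k_\varphi(x,y):=\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}.
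\end{equation}
All solutions below have mass at most some fixed $M_0$, on which constants may depend. Thus
\begin{equation}\label{lip}
\Big|\frac{\dd}{\dd t}\int\varphi\rho\Big|\leq C\|D^2\varphi\|_{L^\infty}.
\end{equation}
In particular $\rho(t)$ has a narrow limit $\rho(T)$ at a finite blow-up time. The \emph{rescaling} of $\rho$ at $(\bar t,\bar x)$ by a factor $L$ is the solution $L^2\rho(\bar t+L^2t,\bar x+Lx)$.

The first result is a quantitative form of the $8\pi$ threshold of \cite{SS}. Its proof localizes the symmetrization method of \cite{DNR}.

\begin{theorem}\label{reg}
If $\int_{B_r(x)}\rho(s)\leq8\pi-\eta$ for all $s\in[t-r^2,t]$, with $\eta>0$, then $\rho(t,x)\leq C\eta^{-2}r^{-2}$.
\end{theorem}

\begin{proof}
We may take $(t,x,r)=(0,0,1)$. Suppose first that the mass in $B_1$ stays below a small $\ve_0$, and maximize $(1-\max(|x|,\sqrt{|t|}))^2\rho$ on $[-1,0]\times B_1$. If the maximum exceeds $16$, rescaling at the maximum point gives a solution with $\rho(0,0)=1$ and $\rho\leq4$ on $[-4,0]\times B_2$. Its drift is bounded on $[-1,0]\times B_1$, so the local maximum principle gives $1\leq C\ve_0$, which is false. Hence $\rho(0,0)\leq16$ in this case.

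In general, one of a fixed number of disjoint annuli in $B_1\setminus B_{1/2}$ has mass at most $\ve_0/2$ at time $0$. By \eqref{lip} and the previous case, there are a disc $B$, with $0\in B\subset B_1$, and $h_0=h_0(M_0)\geq1$ such that $\rho<h_0$ on $[-1/h_0,0]\times\partial B$. For these times and $h\geq h_0$ set
$$G(t,h)=\int_B(\rho-h)_+,\qquad \bar G(t,h)=A(1-z)_+^2,\qquad A=8\pi-\frac\eta2,\qquad z=\frac{\eta\sqrt{h_0h}}{40\pi}\Big(t+\frac1{h_0}\Big).$$
We have $G\leq\bar G$ for $t=-1/h_0$ and for $h=h_0$. It suffices to prove $G\leq\bar G$ everywhere, since $\bar G(0,h)=0$ for $h=(40\pi/\eta)^2h_0$.

Otherwise, fix $K>\sup_B\rho$. For some $\ve>0$, $G$ touches $\bar G+\ve e^{Kt}$ for a first time, at a point with $h_0<h<K$. As $G$ is convex in $h$, it is differentiable there. So $\{\rho=h\}\cap B$ is negligible, and $\Omega=\{\rho>h\}\cap B$ has measure $|\Omega|=-\bar G_h$. Since $G>0$, this forces $z<1$. Let $\omega(s)=\delta^{-2}(\delta-|s-h|)_+$ and write
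$$\Big(\int_B\omega(\rho)|\nabla\rho|\Big)^2\leq\int_B\omega(\rho)\int_B\omega(\rho)|\nabla\rho|^2.$$
Let $\delta\to0$. The left side is at least $4\pi|\Omega|-o(1)$, by the coarea formula and the isoperimetric inequality. The first factor on the right is a second difference quotient of $G$, so it is at most $\bar G_{hh}+o(1)$. The second tends to $-\int_\Omega\Delta\rho$. As $|\Omega|=Az(1-z)/h$ and $\bar G_{hh}=Az/(2h^2)$, we obtain
$$G_t=\int_\Omega\Delta\rho+h\int_\Omega\rho\leq-\frac{4\pi|\Omega|}{\bar G_{hh}}+h(G+h|\Omega|)=-\frac\eta2h(1-z)+h\ve e^{Kt}<\bar G_t+K\ve e^{Kt}.$$
This is impossible at a first contact.
\end{proof}

Following the method of weak scaling limits of \cite{Su1}, we call \emph{limit flow} a family of measures $(\mu_t)_{t\in I}$ which is the vague limit of a sequence of solutions whose time intervals converge to $I$. If $I$ contains its right endpoint, we translate slightly in time so that this endpoint is common to the whole sequence; it may be a blow-up time. Limit flows have the following properties.
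\begin{itemize}
\item By \eqref{lip}, every sequence has a subsequence converging to a limit flow, locally uniformly in time. We extract subsequences without further mention. Limit flows satisfy \eqref{lip}, have constant mass and are narrowly continuous. Limits of limit flows are limit flows.
\item By Theorem \ref{reg} and parabolic regularity, the convergence is smooth near every $(t,x)$ with $t>\inf I$ and $\mu_t(\{x\})<8\pi$. There $\mu$ solves \eqref{syst} with $\nabla u=\nabla\Gamma*\mu$.
\item If $\mu_t=8\pi\sum_j\delta_{\xi_j(t)}$ with distinct points, then \eqref{weak}, with test functions which are affine near each $\xi_j$, gives
\begin{equation}\label{ode}
\xi_j'=8\pi\sum_{i\neq j}\nabla\Gamma(\xi_j-\xi_i).
\end{equation}
\end{itemize}
The next lemma is in the spirit of the monotonicity formula of \cite{Wei}, with a rational weight in place of the heat kernel. It implies that a limit flow has no atom larger than $8\pi$ at times $t<\sup I$.

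\begin{lemma}\label{life}
Let $H(t,s)=\max_a\int\frac s{s+|x-a|^2}\rho(t,x)\dd x$. If $H(t,s)>8\pi$, then $T-t\leq Cs/(H(t,s)-8\pi)$.
\end{lemma}

\begin{proof}
We compute at $s=1$, with the maximum attained at $a=0$. Let $\varphi=(1+|x|^2)^{-1}$ and $m_i=\int\varphi^i\rho$. Then $H=m_1$ and $\int x\varphi^2\rho=0$. We have $\Delta\varphi=4\varphi^2-8\varphi^3\geq-4\varphi^2$ and, writing $\varphi_x=\varphi(x)$,
$$-k_\varphi=\varphi_x^2+\varphi_y^2-(\varphi_x+\varphi_y)\varphi_x\varphi_y\frac{(|x|^2-|y|^2)^2}{|x-y|^2}\geq\varphi_x^2+\varphi_y^2-(\varphi_x+\varphi_y)\varphi_x\varphi_y|x+y|^2.$$
Using $|x|^2\varphi=1-\varphi$, we get $-\iint k_\varphi\,\rho\otimes\rho\geq4m_1m_2-2m_1^2$. By scaling, for any $s$ and with the maximizing $a$ frozen,
$$s\,\partial_tm_1\geq m_2\Big(\frac{m_1}\pi-4\Big)-\frac{m_1^2}{2\pi},\qquad s\,\partial_sm_1=m_1-m_2.$$
The function $H$ is locally Lipschitz. Along the curve $s'=H/\pi-4$ we find $sH'\geq H(H-8\pi)/(2\pi)$, so $H(H-8\pi)/s$ is nondecreasing. Since $H\leq M_0$ and $s'\geq4$, the claim follows.
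\end{proof}

We now classify ancient limit flows of critical mass. As in \cite{BC1}, the rigidity comes from the dissipation of $J$.

\begin{theorem}\label{liou}
A limit flow of mass at most $8\pi$, on an interval unbounded from below, is constant in time. It is zero, a bubble, or a Dirac mass $8\pi\delta_a$.
\end{theorem}

\begin{proof}
Suppose that $\mu_t$ is neither zero nor of the form $8\pi\delta_a$. Then $\mu$ is smooth and bounded for times near $t$. Let $\eta=8\pi-\mu_t(B_R(x))$. By \eqref{lip}, the mass in $B_{R/2}(x)$ is at most $8\pi-\eta/2$ during $[t-c\eta R^2,t]$. Theorem \ref{reg} gives $\mu_t(x)\leq C\eta^{-3}R^{-2}$, that is,
\begin{equation}\label{tail}
8\pi-\mu_t(B_R(x))\leq C\big(R^2\mu_t(x)\big)^{-1/3}.
\end{equation}
In particular the mass is $8\pi$, and at this mass $J$ is invariant under rescaling.

Let $\mathcal K$ be the set of all such densities $\mu_t$, over all flows as in the statement, rescaled so that their maximum is $8$ and is attained at $0$. By \eqref{tail} they have uniformly bounded moments of order $1/2$. By the properties of limit flows, $\mathcal K$ is compact in $L^1$, and $J$ is continuous on it. Take a flow for which $\mu_0$ maximizes $J$ on $\mathcal K$. For small $t<0$, a rescaling of $\mu_t$ belongs to $\mathcal K$, so $J(\mu_t)\leq J(\mu_0)$. Thus the dissipation $\int\mu|\nabla\log\mu-\nabla u|^2$ vanishes, and $-\Delta\log\mu_0=\mu_0$. The only solutions of finite mass are the bubbles \cite{ChL}. But the bubbles are exactly the minimizers of $J$ at mass $8\pi$ \cite{CaL}. Hence $\mathcal K=\{U\}$.

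So every $\mu_t$ is of one of the three types. The set of times at which $\mu_t$ equals a given bubble is closed. It is also open, since for nearby times $\mu$ is a smooth solution all of whose values are steady states. In the remaining cases we use the conservation of mass and \eqref{ode}.
\end{proof}

\begin{lemma}\label{bubble}
Let solutions $\rho_n$, smooth on $[-1,0]$, converge to a limit flow with $\mu_0=8\pi\delta_0$ in a neighborhood of $\overline B_r$. Let $a_n$ maximize $\rho_n(0,\cdot)$ on $\overline B_r$, with value $8\lambda_n^{-2}$. Then $a_n,\lambda_n\to0$. If $\lambda_n\leq r_n\to0$ and $\lambda_n/r_n\to\lambda$, the rescalings at $(0,a_n)$ by $r_n$ converge to the constant flow $U_{\lambda,0}$, understood as $8\pi\delta_0$ if $\lambda=0$. For large $n$ the maximum point is unique and nondegenerate.
\end{lemma}

\begin{proof}
The first claim holds because $\rho_n(0,\cdot)\to0$ locally uniformly in $\overline B_r\setminus\{0\}$. The limits of the rescalings have mass at most $8\pi$, so Theorem \ref{liou} applies. For $r_n=\lambda_n$ the limit is bounded by $8$ at time $0$. The convergence is therefore smooth, and the limit is $U$. This identifies the limit at larger scales as well. A second maximum point is excluded at distance $O(\lambda_n)$ by smooth convergence, and farther away because it would carry a second mass $8\pi$.
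\end{proof}

\section{The solution near the blow-up time}\label{3}

The first part of the next theorem is Suzuki's quantization theorem \cite{Su1,Su2}. We include the argument because it is needed for the third part.

\begin{theorem}\label{struct}
Let $\rho_0\in X_M$, $M>8\pi$.
\begin{enumerate}
\item We have $\rho(T)=\sum_p8\pi k_p\delta_{x_p}+f$, with a finite nonempty sum, integers $k_p\geq1$ and $f\in L^1$. Away from the points $x_p$, $\rho$ is smooth up to time $T$.
\item The time $T$ is continuous on $X_M$, and $N=\sum_pk_p$ is upper semicontinuous.
\item For $t$ near $T$ there are smooth functions $\xi_j(t),\lambda_j(t)$, $1\leq j\leq N$, such that, as $t\to T$,
$$\rho(t)-\sum_jU_{\lambda_j(t),\xi_j(t)}\to f\ \mbox{ in }L^1,\qquad\lambda_j\to0,\qquad(\lambda_j^2)'\to0.$$
Exactly $k_p$ of the $\xi_j$ tend to $x_p$. For these, $(\xi_j(t)-x_p)/\sqrt{T-t}$ converge to distinct limits $y_j^*$.
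\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Quantization.} Let the $x_p$ be the atoms of $\rho(T)$ of mass at least $8\pi$. By Theorem \ref{reg}, $\rho$ is smooth up to time $T$ elsewhere, and there is at least one $x_p$, as otherwise $\rho$ would be bounded. Let $x_p=0$ have mass $m$, and let $(\mu_t)_{t\leq0}$ be a limit of rescalings at $(T,0)$ by factors tending to $0$. Then $\mu_0=m\delta_0$. Given $t<0$, tightness shows that $\mu$ is smooth on $[t,0]\times\{|x|>R\}$ for large $R$. It vanishes there by the strong maximum principle. The same principle spreads this vanishing, at time $t$, to the connected set $\{x:\mu_t(\{x\})<8\pi\}$. By Lemma \ref{life}, $\mu_t$ consists of $k=m/8\pi$ distinct atoms of mass $8\pi$. This proves (1).

The set of these limit flows is compact, so their configurations at $t=-1$ are uniformly bounded and uniformly separated. Lemma \ref{bubble} and the implicit function theorem give $k$ smooth curves $\xi_j(t)$ of local maxima, with values $8\lambda_j^{-2}$. Smooth convergence to a steady state gives $(\lambda_j^2)'\to0$. The corresponding bubbles exhaust the atomic mass of $\rho(T)$, which gives the convergence in $L^1$.

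\emph{Continuity.} On a small circle around $x_p$, $\rho$ is smooth and positive up to time $T$. The minimum principle for $\partial_t\rho=\Delta\rho-\nabla u\cdot\nabla\rho+\rho^2$ gives $f\geq c>0$ near $x_p$. Hence, for small $s$,
$$\int\frac s{s+|x-x_p|^2}\,\dd\rho(T)\geq8\pi+cs\log\frac1s.$$
Let $\rho_0^n\to\rho_0$, with blow-up times $T_n$. If $T_n\geq T+\ve$, then $\rho_n(T)\rightharpoonup\rho(T)$ by \eqref{lip}, and Lemma \ref{life} gives $\ve\leq C/\log(1/s)$ for all small $s$. This is absurd, so $T_n\to T$. By \eqref{lip} again, $\rho_n(T_n)\to\rho(T)$ narrowly. These measures have a bounded number of atoms, so $N$ is upper semicontinuous.

\emph{Convergence of the configuration.} We pass to the variables $y=x/\sqrt{T-t}$, $\tau=-\log(T-t)$, and still write $\rho$ for the density. This adds a drift $y/2$ to the equation. Let $\chi$ be a radial cut-off, equal to $1$ on $B_{r_1}$ and supported in $B_{2r_1}$, with $r_1$ small. For large $\tau$ the implicit function theorem gives centers $y_j(\tau)$, at distance $o(1)$ from the rescaled $\xi_j$, such that $\rho_j:=\chi(\cdot-y_j)\rho$ has barycenter $y_j$. Set
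$$m_j=\int\rho_j,\qquad I_q^j=\int|y-y_j|^q\rho_j,\qquad I_q=\sum_jI_q^j,\qquad E=\int_{\min_j|y-y_j|\geq r_1/2}\frac\rho{1+|y|}.$$
Then $m_j\to8\pi$ and $I_q,E\to0$. For $\varphi$ a fixed $C^2$ function of $y-y_j$, \eqref{weak} gives
\begin{equation}\label{mom}
\frac\dd{\dd\tau}\int\varphi\rho_j=\int\big(\Delta\varphi+\nabla\varphi\cdot(v_j-y_j')\big)\rho_j-\frac1{4\pi}\iint k_\varphi\,\rho_j\otimes\rho_j+O\big((1+|y_j'|)E\big).
\end{equation}
Here $v_j=y/2+\sum_{i\neq j}\nabla\Gamma*\rho_i$ is smooth on the support of $\rho_j$, with bounds independent of $r_1$. Taking $\varphi=y-y_j$, $1$ and $|y-y_j|^2$, we find
\begin{gather}
y_j'=\nabla_{y_j}W+O\Big(\sum_i|m_i-8\pi|+I_2+E\Big),\qquad W=\frac14\sum_j|y_j|^2-4\sum_{i<j}\log|y_i-y_j|,\label{grad}\\
m_j'=O(E),\qquad(I_2^j)'=\frac{m_j(8\pi-m_j)}{2\pi}+O(I_2+E).\notag
\end{gather}
Integrating the last identity against a bump function in $\tau$ gives
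\begin{equation}\label{mass}
|m_j(\tau)-8\pi|\leq C\int_\tau^{\tau+1}(I_2+E).
\end{equation}

Next, $I_1^j=o((I_3^j)^{1/3})$. Indeed, let $L^3$ be the third moment of $\rho_j$ about the center of its bubble. Since $U$ has infinite third moment, the width of the bubble is $o(L)$. So all but $o(1)$ of the mass of $\rho_j$ lies within $o(L)$ of this center, and H\"older's inequality gives the claim. Consequently $I_1^jI_2^j=o(I_3^j)$. For $\varphi=|y|^5$ we have $\Delta\varphi=25|y|^3$ and
$$k_\varphi(y,z)\leq5(|y|^3+|z|^3)+C(|y|^2|z|+|y||z|^2).$$
Thus \eqref{mom} yields $I_5'\geq(25-20-Cr_1^2-o(1))I_3-C_{r_1}E$. We fix $r_1$ small, and obtain $\int_\tau^\infty I_3\leq C\int_\tau^\infty E$ for large $\tau$.

We control $E$ through the mass which flows to infinity. Let $\omega(y)=\omega_1(|y|/R)$, where $\omega_1$ is smooth, equal to $1$ on $[0,1]$, concave on $[1,2]$, proportional to $1/s$ for $s\geq3$, and has $\omega_1'<0$ on $(1,\infty)$. Then
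$$\frac\dd{\dd\tau}\int\omega\rho=\int\Big(\Delta\omega+\frac y2\cdot\nabla\omega+\nabla u\cdot\nabla\omega\Big)\rho.$$
We have $\Delta\omega\leq0$ on $B_{2R}$. Outside $B_{2R}$ we have $y\cdot\nabla\omega\leq-c\omega$ and $|\Delta\omega|\leq CR^{-2}\omega$. Split $\nabla\omega$ with a cut-off into a part supported in $R\leq|y|\leq4R$ and a part supported in $|y|\geq3R$. For large $R$ and $\tau$ we have $|\nabla u|\leq C/R$ on the first set, so the first part is absorbed by $y\cdot\nabla\omega/4$. After symmetrization the second contributes at most $CR^{-2}\int_{|y|\geq3R}\omega\rho$. For a large fixed $R$ we get
$$\frac\dd{\dd\tau}\int\omega\rho\leq-cE_\infty,\qquad E_\infty:=\int_{|y|\geq2R}\omega\rho.$$
On $B_{4R}$, away from the $y_j$, $\rho$ solves a linear equation with bounded coefficients. Harnack's inequality gives $E(\tau)\leq C(E_\infty(\tau)+E_\infty(\tau+1))$. Since $\int\omega\rho\to8\pi k$,
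$$S(\tau):=\int_\tau^\infty(E+I_3)\leq C\Big(\int\omega\rho(\tau)-8\pi k\Big)\leq C\Big(\sum_j|m_j(\tau)-8\pi|+E(\tau)\Big).$$
We integrate over $[\tau,\tau+1]$ and use \eqref{mass} and $I_2\leq CI_3^{2/3}$. This gives $S(\tau+2)^{3/2}\leq C(S(\tau)-S(\tau+2))$, hence $S(\tau)\leq C\tau^{-2}$. The error $e$ in \eqref{grad} therefore satisfies $\int_\tau^\infty|e|^2\leq C\tau^{-2}$.

A theorem of Huang and Tak\'a\v c \cite{HT}, based on the \L ojasiewicz inequality, states the following. If $W$ is analytic and $\int_\tau^\infty|e|^2=O(\tau^{-1-\delta})$ for some $\delta>0$, then every solution of $y'=\nabla W(y)+e$ which stays in a compact subset of the domain of $W$ converges. This completes the proof of (3).
\end{proof}

\section{Generic blow-up, for arbitrary supercritical mass}\label{4}

\begin{theorem}\label{main}
For every $M>8\pi$, the set $\{\rho_0\in X_M:N(\rho_0)=1\}$ is open and dense in $X_M$ for the $L^1$ norm. For such data the solution has exactly one blow-up point $x_*$, and there is $f\in L^1$ such that, as $t\to T$,
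$$\rho(t)-U_{\lambda(t),a(t)}\to f\ \mbox{ in }L^1,\qquad a(t)\to x_*,\qquad\lambda(t)=o(\sqrt{T-t}).$$
\end{theorem}

Everything except density is contained in Theorem \ref{struct}. Suppose that $N\geq2$ on a nonempty open set. The subset where $N$ is smallest is open, by upper semicontinuity. We can thus fix a positive Schwartz function $\rho_0\in X_M$ such that
\begin{equation}\label{const}
\mbox{the multiplicity equals a constant $N\geq2$ in a neighborhood of $\rho_0$.}
\end{equation}
The rest of the paper derives a contradiction. We write $\rho,T,\xi_j,\lambda_j,y_j^*$ for the objects attached to $\rho_0$. We fix $t_0<T$ and $r_0<1/10$ such that $|\xi_i-\xi_j|\geq10r_0\sqrt{T-t}$ on $[t_0,T)$ for $i\neq j$. For each blow-up point, with $i,j$ running over its bubbles, consider the symmetric matrix $B$ given by
\begin{equation}\label{B}
(Bb)_j=8\pi\sum_{i\neq j}D^2\Gamma(y_j^*-y_i^*)(b_j-b_i).
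\end{equation}
We fix $\gamma\in(0,1)$ such that $\gamma/2$ is not an eigenvalue of any of these matrices.

\medskip\noindent{\bf A minimization problem.-} Let $\delta_n\to0$. Given times $t_n\to T$, set
$$R_n=\delta_n^{-1}\max_j\lambda_j(t_n),\qquad S_n=t_n+R_n^2,\qquad\ell(t)=\ell_n(t)=\sqrt{S_n-t}.$$
Let $\chi$ now be a radial cut-off, equal to $1$ on $B_{2r_0}$ and supported in $B_{3r_0}$, and put
$$\chi_j(t,x)=\chi\Big(\frac{x-\xi_j(t)}{\ell(t)}\Big),\qquad\eta_j=\Big(1-\frac{|x-\xi_j(t)|^2}{\ell(t)^2}\Big)\chi_j.$$
Once $\delta_n$ is fixed, we take $t_n$ so close to $T$ that $R_n\leq\delta_n\sqrt{T-t_n}$, and that $\int\chi_j\rho(t_n)<8\pi$ for an index $j$ maximizing $\lambda_j(t_n)$. The latter is possible because $\int\chi U_{\delta_n,0}<8\pi$. We may assume that this index is $j=2$.

We call \emph{late} a sequence of times $t_n'\leq t_n$ with $t_n'\to T$. Since $(\lambda_j^2)'\to0$, we have $\lambda_j/\ell\to0$ along late sequences. Hence, if we rescale $\rho$ at $(S_n,x_n)$ by $\ell(t_n')$, for any points $x_n$, the limit flow is $8\pi\sum\delta_{\xi_j(t)}$. The sum runs over the limits of those rescaled curves which stay bounded, and we keep the name $\xi_j$ for these limits. By Theorem \ref{struct} and \eqref{ode}, there are three possibilities:
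\begin{equation}\label{list}
\mbox{no atom;}\qquad\mbox{one fixed atom;}\qquad\xi_j(t)=\bar x+\sqrt{\bar T-t}\;y_j^*\ \mbox{ with }\bar T\geq0.
\end{equation}
In the last case $j$ runs over the bubbles of one blow-up point.

Let $(e_i)_{i\geq1}$ be dense in the unit ball of $\{e\in C_0(\R^2):\int e\rho_0=0\}$. For a small square-summable sequence $v$, let $\rho^v$ be the solution with datum $\rho_0(1+\sum_i2^{-i}v_ie_i)$, and $T(v)$ its blow-up time. If $T(v)\geq t_n$, define
\begin{gather*}
\Theta_1(v)=\int\frac{|x-\xi_1(t_n)|^2}{R_n^2}\chi_1(t_n)\,\dd\rho^v(t_n),\qquad\Theta_2(v)=\max_z\int\Big(1-\frac{|x-z|^2}{R_n^2}\Big)\chi_2(t_n)\,\dd\rho^v(t_n),\\
D_j(t;v)=\int\eta_j(t)\,(\rho^v(t)-\rho(t)).
\end{gather*}
By our choice, $\Theta_2(0)<8\pi$. For a small fixed $\ve_1>0$ we minimize, over $\{\|v\|\leq\ve_1,\ T(v)\geq t_n\}$,
$$\cJ_n(v)=\Theta_1(v)+\Big(\frac{\Theta_2(v)-\Theta_2(0)}{8\pi-\Theta_2(0)}\Big)_+^2+\sum_j\int_{t_0}^{t_n}D_j(t;v)^2\frac{\dd t}{\ell(t)^2}+\|v\|^2.$$
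Weak convergence of $v$ implies $L^1$ convergence of the data. So the admissible set is weakly compact, by the continuity of $T$, and the first three terms are weakly continuous, by \eqref{lip}. A minimizer $v_n$ exists, and $\cJ_n(v_n)\leq\cJ_n(0)=\Theta_1(0)\to0$. In particular $v_n\to0$. We write $\rho_n=\rho^{v_n}$.

\medskip\noindent{\bf The minimizers follow the reference solution.-} We claim that
\begin{equation}\label{P}
\mbox{along late sequences, the above rescalings of $\rho_n$ and of $\rho$ have the same limits.}
\end{equation}
Indeed, $\rho_n(t_n')\to\rho(T)$ narrowly, by \eqref{lip}. So any fixed number of balls with radii tending to $0$ contain a mass at most $8\pi N+o(1)$. On the other hand, the third term of $\cJ_n$ is scale invariant and tends to $0$. So the limit flow around $\xi_j$ satisfies $\int\eta_j\dd\mu_t=8\pi$ for all $t$. The $\eta_j$ have disjoint supports, and $0\leq\eta_j<1$ except at $\xi_j$. This proves \eqref{P}. It also follows that $\sup_t|D_j(t;v_n)|\to0$.

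Next, $T(v_n)>t_n$ for large $n$. Otherwise, by \eqref{const}, $\rho_n(t_n)$ has atoms whose masses are multiples of $8\pi$ and add up to $8\pi N$. By the previous paragraph, one of them lies at distance $o(R_n)$ from $\xi_2(t_n)$. Taking $z$ at this atom gives $\Theta_2(v_n)\geq8\pi$, hence $\cJ_n(v_n)\geq1$, which is false.

By \eqref{P} and Lemma \ref{bubble}, there is $t_*\in(t_0,T)$ such that, for large $n$ and $t\in[t_*,t_n]$, the function $\rho_n(t)$ has a unique maximum point $a_{j,n}(t)$ in $B_{3r_0\ell}(\xi_j)$. We write its value as $8\lambda_{j,n}(t)^{-2}$. Both functions are smooth in $t$. Along late sequences, $|a_{j,n}-\xi_j|+\lambda_{j,n}=o(\ell)$ and $(\lambda_{j,n}^2)'\to0$. We set
$$d=d_{j,n}(t,x)=\lambda_{j,n}(t)+|x-a_{j,n}(t)|.$$
Rescaling by $d$ and using smooth convergence, we also obtain
\begin{equation}\label{crude}
|\nabla^i\rho_n|\leq C_i\,d^{-2-i}\qquad\mbox{on }B_{2r_0\ell}(a_{j,n}).
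\end{equation}
Outside these balls, $|\nabla^i\rho_n|\leq C_i\ell^{-2-i}$ in the same way.

\medskip\noindent{\bf Optimality conditions.-} The adjoint of the linearization of \eqref{syst} around $\rho_n$ is
$$\cL_n\varphi=\Delta\varphi+\nabla u_n\cdot\nabla\varphi+\cN_n[\varphi],\qquad\cN_n[\varphi](x)=-\int\nabla\Gamma(x-y)\cdot\nabla\varphi(y)\,\rho_n(y)\,\dd y.$$
Equivalently, $\cL_n\varphi=\Delta\varphi-\frac1{2\pi}\int k_\varphi(\cdot,y)\rho_n(y)\dd y$. So $\cL_n$ maps the space
$$\cQ=\{p+b\cdot x+c|x|^2\}$$
into the constants. Since $v_n$ is an interior minimizer, differentiating $\cJ_n$ gives
\begin{equation}\label{opt}
\int\varphi_n(0)\,\rho_0\,e_i=-2^{i+1}v_{n,i}\to0\qquad\mbox{for every }i,
\end{equation}
where $\varphi_n$ solves the backward problem
\begin{equation}\label{adj}
\begin{cases}\partial_t\varphi_n+\cL_n\varphi_n=-g_n\quad\mbox{ on }[0,t_n],\\[2pt]
\varphi_n(t_n)=R_n^{-2}|x-\xi_1|^2\chi_1+\alpha_n\big(1-R_n^{-2}|x-z_n|^2\big)\chi_2.\end{cases}
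\end{equation}
Here $g_n=2\ell^{-2}\mathbf 1_{t\geq t_0}\sum_jD_j\eta_j$, $\alpha_n\geq0$, and $z_n$ is the barycenter of $\chi_2\rho_n(t_n)$. The terminal datum shows that
$$A_n:=\sup_{0\leq t\leq t_n}\ell(t)^{-\gamma}\|\nabla\varphi_n(t)\|_{L^\infty}\geq c(1+\alpha_n)R_n^{-1-\gamma}\to\infty.$$
We divide $\varphi_n$ and $g_n$ by $A_n$ and keep their names. The integrals in \eqref{opt} still tend to $0$, and
\begin{equation}\label{norm}
\sup_t\ell^{-\gamma}\|\nabla\varphi_n\|_{L^\infty}=1,\qquad|\nabla^ig_n|\leq o(1)\,\ell^{\gamma-1-i},\qquad|\nabla^i\varphi_n(t_n)|\leq C_iR_n^{\gamma+1-i}.
\end{equation}
The term $\cN_n[\varphi]$ is locally one derivative more regular than $\rho_n\nabla\varphi$. So parabolic regularity and \eqref{crude} give, for $t\geq t_*$, $i\geq1$ and $\theta>0$,
\begin{equation}\label{outer}
|\nabla^i\varphi_n|\leq C_{i,\theta}\,\ell^{\gamma+1-i}\qquad\mbox{where }\min_j|x-a_{j,n}|\geq\theta\ell.
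\end{equation}
The key point is to have an estimate inside the bubbles, uniformly in their width.

\begin{lemma}\label{key}
Fix $j$ and write $a=a_{j,n}(t)$. Let $P=p+b\cdot(x-a)+c|x-a|^2$ be the element of $\cQ$ which has the same value, gradient and Laplacian as $\varphi_n(t)$ at $a$. Then, for large $n$ and $t\in[t_*,t_n]$,
$$|c|\leq C\ell^{\gamma-1},\qquad|\nabla^i(\varphi_n-P)|\leq C\ell^{\gamma-3}d^{4-i}\quad\mbox{on }B_{r_0\ell}(a),\quad0\leq i\leq5,$$
with $C$ independent of $n$ and $t$.
\end{lemma}

We postpone its proof to the next section, and first use it to conclude.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $(t_n',x_n)$ with $|\nabla\varphi_n(t_n',x_n)|\geq\ell(t_n')^\gamma/2$. We are free to subtract a constant from $\varphi_n$.

\emph{First case: $t_n'$ stays away from $T$.} On each interval $[0,T-\ve]$ the $\rho_n$ are uniformly bounded and converge to $\rho$ in $L^1$, and the $\nabla\varphi_n$ are uniformly H\"older continuous. If $|x_n|\to\infty$, then $\nabla\varphi_n(t,x_n+\cdot)$ converges to a nonzero solution of $\partial_tw+\Delta w=0$ with $|w|\leq(T-t)^{\gamma/2}$, which is impossible.

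If $x_n$ is bounded, then $\varphi_n$ converges to a solution $\varphi$ of the homogeneous adjoint equation around $\rho$, with $w=\nabla\varphi$ bounded and not identically zero. By \eqref{opt}, $w(0)=0$. On $[0,T-\ve]$ we have $\rho\leq C(1+|x|^2)^{-1}$, by the maximum principle, and $\|\nabla\cN[\varphi]\|_{L^2}\leq\|\rho w\|_{L^2}$. So $\tilde w=(1+|x|^2)^{-1}w$ satisfies $\|\partial_t\tilde w+\Delta\tilde w\|_{L^2}\leq C\|\tilde w\|_{H^1}$. Backward uniqueness for this differential inequality \cite{BT} gives $w\equiv0$, a contradiction.

\emph{Second case: $t_n'$ is late.} We rescale at $(S_n,x_n)$ by $L_n=\ell(t_n')$, and divide $\varphi_n$ by $L_n^{1+\gamma}$. The terminal time becomes $-R_n^2/L_n^2$, and tends to some $\bar s\in[-1,0]$. By \eqref{P}, $\rho_n$ converges to one of the flows \eqref{list}. By \eqref{outer} and Lemma \ref{key}, $\nabla\varphi_n$ converges locally uniformly to a gradient $\nabla\varphi$, up to the time $\bar s$ if $\bar s<0$, and
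$$|\nabla\varphi|\leq|t|^{\gamma/2},\qquad|\nabla\varphi(-1,0)|\geq1/2.$$
Near each atom, with $z=x-\xi_j(t)$,
$$\varphi=p_j(t)+b_j(t)\cdot z+c_j(t)|z|^2+\psi_j(t,z),\qquad|c_j|\leq C|t|^{\frac{\gamma-1}2},\qquad|\nabla^i\psi_j|\leq C|t|^{\frac{\gamma-3}2}|z|^{4-i}.$$
Away from the atoms,
\begin{equation}\label{limadj}
\partial_t\varphi+\Delta\varphi+8\pi\sum_i\nabla\Gamma(x-\xi_i)\cdot(\nabla\varphi-b_i)=0.
\end{equation}
We show that $\nabla\varphi\equiv0$.

Put $Y=8\pi\sum_{i\neq j}\nabla\Gamma(x-\xi_i)-\xi_j'$ and $h=Y\cdot b_j-8\pi\sum_{i\neq j}\nabla\Gamma(x-\xi_i)\cdot b_i$. Near $z=0$ the function $h$ is harmonic and $Y$ is divergence-free, and $Y(0)=0$ by \eqref{ode}. With $r=|z|$, equation \eqref{limadj} reads, in the sense of distributions in time,
\begin{equation}\label{expand}
p_j'+b_j'\cdot z+c_j'r^2-4c_j+h+2c_jY\cdot z+\partial_t\psi_j+\Delta\psi_j-\frac4r\partial_r\psi_j+Y\cdot\nabla\psi_j=0.
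\end{equation}
The terms of order $0$ and $1$ in $z$ give
\begin{equation}\label{pb}
p_j'=4c_j-h(0),\qquad b_j'=-8\pi\sum_{i\neq j}D^2\Gamma(\xi_j-\xi_i)(b_j-b_i).
\end{equation}
Averaging \eqref{expand} over circles, and denoting averages by a bar, we then get
$$c_j'r^2+\partial_t\bar\psi_j+r^3\partial_r(r^{-3}\partial_r\bar\psi_j)=O(r^4).$$
Divide by $r^3$, and integrate over a time interval $[t,t']$ and over $\ve<r<r_2$, with $r_2$ small and fixed. Since $r^{-3}\partial_r\bar\psi_j$ is bounded, so is $(c_j(t')-c_j(t))\log\ve$ as $\ve\to0$. Thus $c_j$ is constant. Letting $t\to-\infty$ gives $c_j=0$, because $\gamma<1$.

If $\bar s<0$, then $\varphi(\bar s)$ is, up to a constant, a multiple of the limit of one of the two terms of the terminal datum in \eqref{adj}. Each of them has a nonzero coefficient of $|z|^2$ at its atom. So this multiple is zero, and $\nabla\varphi(\bar s)=0$.

In all cases, therefore, $b_j(t)\to0$ as $t\to\bar s$. If the atoms stay apart up to time $\bar s$, then \eqref{pb} gives $b=0$. Otherwise $\bar s=\bar T=0$ in \eqref{list}, and \eqref{pb} reads $b'=-|t|^{-1}Bb$ with $B$ as in \eqref{B}. Its solutions are combinations of the powers $|t|^\kappa$, with $\kappa$ an eigenvalue of $B$. As $|b_j|\leq|t|^{\gamma/2}$ on $(-\infty,0)$, our choice of $\gamma$ gives $b=0$ again.

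Now \eqref{pb} shows that the $p_j$ are constant. They are equal, since $\nabla\varphi$ vanishes at the terminal time, and we may take them to be zero. So $\varphi$ solves the drift-diffusion equation \eqref{limadj} with $b=0$, vanishes on the curves $\xi_j$ and at the terminal time, and grows at most linearly. The maximum principle gives $\varphi\equiv0$. If there is no atom, \eqref{limadj} is the backward heat equation and $\nabla\varphi\equiv0$ as well. This contradicts $|\nabla\varphi(-1,0)|\geq1/2$.
\end{proof}

\section{Estimates inside a concentrated bubble}\label{5}

It remains to prove Lemma \ref{key}. The exponent $4$ is critical for the radial part of $\varphi_n$, in agreement with the logarithmic corrections found in \cite{RS,CGMN1}. We treat this part by a maximum principle. The non-radial part is subcritical, and we treat it by rescaling and Liouville theorems, as in Simon's proof of the Schauder estimates \cite{Sim}.

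We write $r=|x|$, and $\bar f$ for the average of $f$ over circles centered at $0$. In the next two lemmas, the unknowns are locally Lipschitz in the time $s\in(-\infty,0]$ and at least $C^4$ in $x$.

\medskip\noindent{\bf Two Liouville lemmas.-} The first one is a comparison argument.

\begin{lemma}\label{comp}
Let $\bar f=0$ and $\partial_sf=\Delta f+\kappa(r)r^{-1}\partial_rf+G$ for $r>R\geq0$, with $\kappa$ bounded. Call $\beta$ admissible if $\sup_{r>R}(\beta^2+\kappa(r)\beta)<1$, and suppose that $|f|\leq Cr^{\beta'}$ with $\beta'$ admissible.
\begin{enumerate}
\item If $R=0$ and $G=0$, then $f=0$.
\item If $R>0$ and $|G|\leq Cr^{\beta-2}$ with $\beta$ admissible, then $|f|+r|\nabla f|\leq Cr^\beta$ for $r\geq2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(s,r)$ be the $L^2$ mean of $f$ on the circle of radius $r$. By Wirtinger's inequality, where $w>0$ we have
$$w_s\leq w_{rr}+(1+\kappa)r^{-1}w_r-r^{-2}w+\sup_{|x|=r}|G|.$$
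Admissible powers of $r$ are strict supersolutions. Subtract $Kr^\beta+\ve(r^{\beta'+\delta}+r^{\beta'-\delta})$ from $w$, with $\delta$ small, $K=0$ in the first case and $K$ large in the second. The positive part of the difference is a bounded subsolution, supported in a fixed compact interval of $r$ and vanishing at its ends. Because of the term $-r^{-2}w$, its maximum decays exponentially in $s$. Being defined for all $s\leq0$, it vanishes. We let $\ve\to0$, and use local parabolic estimates to get pointwise bounds.
\end{proof}

For the drift generated by $U$ we have $\kappa=\pm4r^2/(1+r^2)$. For large $R$, the admissible exponents then include $[-4,0]$ for the plus sign, and $[-1/5,4]$ for the minus sign. In particular,
\begin{equation}\label{harm}
\nabla\cdot(U\nabla f)=0,\quad\bar f=0,\quad|f|\leq C(1+r)^4\qquad\Longrightarrow\qquad f=0,
\end{equation}
since $f$ tends to $0$ at infinity by Lemma \ref{comp}, and the maximum principle applies.

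\begin{lemma}\label{linU}
Suppose that $\bar\sigma=0$, $-\Delta v=\sigma$ and $\partial_s\sigma=\nabla\cdot(U\nabla(\sigma/U-v))$ on $(-\infty,0]\times\R^2$, with $|\sigma|\leq C(1+r)^{-1/2}$ and $|\nabla v|\leq C(1+r)^{1/2}$. Then $\sigma=e(s)\cdot\nabla U$ for some vectors $e(s)$.
\end{lemma}

\begin{proof}
The equation reads
$$\partial_s\sigma=\Delta\sigma+\frac{4r}{1+r^2}\partial_r\sigma+2U\sigma-\nabla U\cdot\nabla v.$$
Lemma \ref{comp} gives $\sigma=O(r^{-5/2})$. Hence $\nabla v=\nabla\Gamma*\sigma+q(s)$, with $q$ bounded. Let $\mathcal Mz=z/U-\Gamma*z$, so that $\mathcal M\partial_iU=0$. Then $\hat\sigma=\sigma+(\int_0^sq)\cdot\nabla U$ solves
$$\partial_sz=\nabla\cdot(U\nabla\mathcal Mz).$$
For $h>0$, the difference $z(s)=\hat\sigma(s)-\hat\sigma(s-h)$ solves the same equation, and is $O(r^{-5/2})$ uniformly in $s$. Lemma \ref{comp} now gives $|z|+r|\nabla z|\leq CU$. So $g=\mathcal Mz$ is bounded, and $\bar g=0$.

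Consider $\mathcal E=\int z\mathcal Mz$. Under stereographic projection it becomes $2\int_{\mathbb S^2}f\,(1-2(-\Delta_{\mathbb S^2})^{-1})f$, with $f=z/U$. Hence $\mathcal E\geq0$ and, as $\bar z=0$, equality holds only if $z$ lies in the span of $\partial_1U$ and $\partial_2U$. By Wirtinger's and H\"older's inequalities,
$$\mathcal E'=-2\int U|\nabla g|^2\leq-2\int\frac{Ug^2}{r^2},\qquad\mathcal E\leq C\int U|g|\leq C\Big(\int\frac{Ug^2}{r^2}\Big)^{1/3}.$$
Thus $\mathcal E'\leq-c\mathcal E^3$ on $(-\infty,0]$, which forces $\mathcal E=0$.

It follows that $\hat\sigma(s)-\sigma(0)$ lies in that span for all $s$. The equation then gives $\nabla\cdot(U\nabla\mathcal M\sigma(0))=k\cdot\nabla U$ for some vector $k$. By \eqref{harm}, $\mathcal M\sigma(0)=k\cdot x$. Integrating against $\nabla U$ gives $k=0$. So $\sigma(0)=U\,\Gamma*\sigma(0)$ is $O(U)$ and has $\mathcal E=0$, and it lies in the span too.
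\end{proof}

\noindent{\bf The density is almost radial.-} From now on we fix $j$, drop the indices $j$ and $n$, and use the moving coordinate $x-a(t)$, which we call $x$. Thus $d=\lambda+r$ and $\nabla\rho(t,0)=0$. We set
$$\sigma=\rho-\bar\rho,\qquad V=\nabla u-a',\qquad Y=V-\nabla\bar u.$$
The field $Y$ is a gradient, with $\nabla\cdot Y=-\sigma$. From $\partial_t\rho=\Delta\rho-\nabla\cdot(\rho V)$ we get
\begin{equation}\label{sig}
\partial_t\sigma=\Delta\sigma-\nabla\cdot(\sigma\nabla\bar u+\bar\rho Y)-\nabla\cdot(\sigma Y)+\overline{\nabla\cdot(\sigma Y)}.
\end{equation}

\begin{lemma}\label{round}
For $t\in[t_*,t_n]$, $r\leq r_0\ell$ and $0\leq i\leq5$ we have, uniformly in large $n$,
$$|\nabla^i\sigma|\leq C\ell^{-3/2}d^{-1/2-i},\qquad|\nabla^iY|\leq C\ell^{-3/2}d^{1/2-i}.$$
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda_n$ be the best constant in the first inequality, on the larger set $r\leq2r_0\ell$. Differentiating $\nabla\rho(t,0)=0$ in time gives
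$$D^2\rho(0)\,Y(0)=\nabla\Delta\rho(0)=\nabla\Delta\sigma(0).$$
Since $\lambda^4D^2\rho(0)$ is close to $D^2U(0)$, this gives $|Y(0)|\leq C\Lambda\ell^{-3/2}\lambda^{1/2}$. Moreover, $Y+a'$ is the field generated by $\sigma$ inside $B_{2r_0\ell}$ and by $\rho$ outside. The usual potential estimates for $Y-Y(0)$ and its derivatives give the second inequality, with the constant $C(\Lambda+1)$. So we only have to bound $\Lambda$.

Suppose that $\Lambda\to\infty$, and take a point $(t',x')$ and an index $i$ at which the constant $\Lambda$ is attained. Let $L=d(t',x')$. Then $t'\to T$, since the solutions are uniformly smooth for earlier times, and $L/\ell\to0$ by \eqref{crude}. By Lemma \ref{bubble}, the rescalings of $\rho$ at $(t',0)$ by $L$ converge to a bubble or a Dirac mass centered at $0$, smoothly away from the Dirac mass. This limit is radial, so
$$\ve:=\Lambda(L/\ell)^{3/2}=L^{2+i}|\nabla^i\sigma(t',x')|\to0.$$
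In the rescaled variables, $\sigma/\ve$ and $Y/\ve$ are $O(d^{-1/2})$ and $O(d^{1/2})$, with the corresponding bounds on their derivatives. Here we use that $\ell(t)/\ell(t')\to1$ on bounded intervals of rescaled time. Parabolic regularity for \eqref{sig} makes $\sigma/\ve$ locally compact in $C^0_tC^5_x$, away from the Dirac mass. Its limit $\sigma_\infty$ is defined on $(-\infty,0]$ and is not zero. The last two terms of \eqref{sig} disappear in the limit.

In the Dirac case, $\partial_t\sigma_\infty=\Delta\sigma_\infty+4r^{-1}\partial_r\sigma_\infty$ and $|\sigma_\infty|\leq r^{-1/2}$, so $\sigma_\infty=0$ by Lemma \ref{comp}. In the bubble case we may assume, after a dilation, that the bubble is $U$. Lemma \ref{linU} gives $\sigma_\infty=e(t)\cdot\nabla U$, and $\nabla\sigma_\infty(t,0)=0$ forces $e=0$. Both cases are contradictory.
\end{proof}

\noindent{\bf The adjoint equation.-} We can now prove the remaining estimate.

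\begin{proof}[Proof of Lemma \ref{key}]
Let $\psi=\varphi-P$, so that $\psi$, $\nabla\psi$ and $\Delta\psi$ vanish at $x=0$. On $B_{r_0\ell}$, both $g$ and the terminal datum belong to $\cQ$, and $\cL$ maps $\cQ$ into the constants. Hence, on this ball and in the moving frame,
\begin{equation}\label{psi}
\partial_t\psi+\Delta\psi+V\cdot\nabla\psi=Z,\qquad Z(t)+\cN[\psi(t)]\in\cQ,\qquad\psi(t_n)=0.
\end{equation}
Let $\Lambda=\Lambda_n$ be the best constant in the claimed bound on $\psi$. Comparing $\nabla\varphi$ at $0$ and at $r=\theta\ell$ gives
\begin{equation}\label{c}
|c|\leq C(\theta^{-1}+\theta^2\Lambda)\,\ell^{\gamma-1}\qquad\mbox{if }\lambda\leq\theta\ell\leq r_0\ell.
\end{equation}
So it suffices to bound $\Lambda$. Suppose that $\Lambda\to\infty$. For times away from $T$ everything is uniformly smooth, and along late sequences $\lambda/\ell\to0$. So \eqref{c} gives $|c|=o(\Lambda)\ell^{\gamma-1}$, uniformly in $t$.

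\emph{Step 1: the radial part.} Let $\cD=r^{-1}\partial_r$ and $F=\cD^2\bar\psi=\cD^2\bar\varphi$. We claim that
\begin{equation}\label{F}
|F|=o(\Lambda)\,\ell^{\gamma-3}\qquad\mbox{uniformly for }r\leq r_0\ell.
\end{equation}
Put $m(t,r)=\int_0^r\bar\rho\,s\,\dd s$, so that $\partial_r\bar u=-m/r$ and $\cD m=\bar\rho$. If $t_*$ is close to $T$, then $m\leq9/2$ on the ball. Since $\Delta\cN[\psi]=\nabla\cdot(\rho\nabla\psi)$, we have $\partial_r\overline{\cN[\psi]}=\bar\rho\,\partial_r\bar\psi+\overline{\sigma\partial_r\psi}$. Averaging \eqref{psi} and applying $\cD$, we find that
$$\partial_t\cD\bar\psi+r\partial_rF+(4-m)F+G,\qquad\mbox{where }G:=\cD\,\overline{Y\cdot\nabla\psi}+r^{-2}\,\overline{\sigma\,x\cdot\nabla\psi},$$
does not depend on $r$. A second application of $\cD$ gives
\begin{equation}\label{Feq}
\mathcal AF:=\partial_tF+\partial_r^2F+\frac{5-m}r\partial_rF-\bar\rho F=-\cD G.
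\end{equation}
By Lemma \ref{round},
$$|\cD G|\leq C\Lambda\ell^{\gamma-9/2}d^{-1/2}\leq C\Lambda\ell^{\gamma-9/2}r^{-1/2}.$$
For $r\leq\lambda$ we have used that circle averages are smooth even functions of $r$, on which $\cD$ costs two derivatives. The same is true of the division by $r^2$, since $\sigma\,x\cdot\nabla\psi$ vanishes at $0$.

On the set $r\leq\theta\ell$, take the barrier $\Phi=\ell^{\gamma-3}\big(2-(r/\theta\ell)^{3/2}\big)$. We have $5-m\geq1/2$ and $|\partial_t\Phi|\leq C\ell^{\gamma-5}$. So, for small $\theta$,
$$\mathcal A\Phi\leq-\theta^{-3/2}\ell^{\gamma-9/2}r^{-1/2}.$$
The function $F$ vanishes at $t=t_n$, and $|F|\leq C_\theta\Phi$ at $r=\theta\ell$ by \eqref{outer}. A positive maximum of $|F|/\Phi$ cannot lie at $r=0$, because $F$ is smooth and even. The maximum principle for \eqref{Feq} gives $|F|\leq(C_\theta+C\theta^{3/2}\Lambda)\Phi$. Together with \eqref{outer} for $r\geq\theta\ell$, this proves \eqref{F}.

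\emph{Step 2: the right-hand side.} We claim that, for $r\leq r_0\ell/2$,
\begin{equation}\label{Z}
|Z|+d\,|\nabla Z|+d^2|D^2Z|\leq C\Lambda\ell^{\gamma-3}d^2.
\end{equation}
First, $|D^2\cN[\psi]|\leq C\Lambda\ell^{\gamma-3}$ there. Indeed, the region $|y-x|\leq d(x)/2$ is handled by \eqref{crude} and the definition of $\Lambda$. In the rest of $B_{r_0\ell}$ we have $d(y)\leq C|x-y|$, so $|x-y|^{-3}|\nabla\psi(y)|\leq C\Lambda\ell^{\gamma-3}$, and this is integrated against $\rho$. Outside the ball we have $|\nabla\psi|\leq2\ell^\gamma+2|c||y|$, so the contribution is $o(\Lambda)\ell^{\gamma-3}$.

Next, $\partial_t\psi$ has vanishing value, gradient and Laplacian at the origin. So \eqref{psi} gives
$$Z(0)=0,\qquad\lambda^{-1}|\nabla Z(0)|+|\Delta Z(0)|\leq C\Lambda\ell^{\gamma-3}.$$
Since $Z+\cN[\psi]\in\cQ$, this proves \eqref{Z}. As $\Delta Z+\nabla\cdot(\rho\nabla\psi)$ is constant in $x$, elliptic regularity gives the corresponding $C^{4,1/2}$ bounds on $Z$ at the scale $d$.

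\emph{Step 3: rescaling.} Take a point $(t',x')$ at which the constant $\Lambda$ is attained, and let $L=d(t',x')$. Then $t'\to T$, and $L/\ell\to0$ by \eqref{outer} and the bound on $c$. We rescale at $(t',0)$ by $L$, reverse the direction of time, and divide $\psi$ by $\Lambda\ell(t')^{\gamma-3}L^4$. By Step 2 and parabolic regularity, we obtain a nonzero limit $\psi_\infty$. The convergence is local in $C^0_tC^5_x$, away from the origin if $\rho$ converges to a Dirac mass. The rescaled $Z$ converges weakly to some $Z_\infty$. If $t_n$ stays at a finite rescaled distance from $t'$, we extend $\psi_\infty$ and $Z_\infty$ by zero. In this way they are always defined for all $s\leq0$.

By Lemma \ref{round}, the rescaled $Y$ tends to $0$. By \eqref{F}, $\bar\psi_\infty$ is a combination of $1$ and $r^2$, and the behavior of $\psi$ at the origin gives $\bar\psi_\infty=0$. The limit equation has radial coefficients, so $\bar Z_\infty=0$. Finally, the rescaled measures $\rho\mathbf 1_{B_{r_0\ell}}$ are tight, as their mass tends to $8\pi$. So the bounds of Step 2 allow us to pass to the limit in $D^2\cN[\psi]$.

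In the Dirac case, $D^2\cN[\psi]\to0$ away from the origin, so $Z_\infty\in\cQ$. As $|Z_\infty|\leq Cr^2$ and $\bar Z_\infty=0$, we get $Z_\infty=0$. Hence
$$\partial_s\psi_\infty=\Delta\psi_\infty-\frac4r\partial_r\psi_\infty,\qquad|\psi_\infty|\leq r^4,$$
and $\psi_\infty=0$ by Lemma \ref{comp}.

In the bubble case we may assume that the bubble is $U$. Put $\zeta=\nabla\cdot(U\nabla\psi_\infty)$, so that $\bar\zeta=0$ and $|\zeta|\leq C(1+r)^{-2}$. The limit equation is
$$\partial_s\psi_\infty=\zeta/U-Z_\infty.$$
Up to an element of $\cQ$ with bounded coefficients, $Z_\infty$ has gradient $D^2\Gamma*(U\nabla\psi_\infty)$. This field is bounded, since $|U\nabla\psi_\infty|\leq C(1+r)^{-1}$ with the corresponding bound on its gradient. The coefficient of $r^2$ in that element vanishes, because $\bar Z_\infty=\bar\zeta=0$. So $-\Delta Z_\infty=\zeta$ and $\nabla Z_\infty$ is bounded. Applying $\nabla\cdot(U\nabla\,\cdot\,)$ to the limit equation, we see that the pair $(\zeta,Z_\infty)$ satisfies the assumptions of Lemma \ref{linU}. Hence $\zeta=e(s)\cdot\nabla U$, and \eqref{harm} gives $\psi_\infty=e(s)\cdot x$. Since $\nabla\psi_\infty(s,0)=0$, we conclude again that $\psi_\infty=0$.

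Both cases are contradictory, so $\Lambda$ is bounded.
\end{proof}

\end{document}
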